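# Birkhoff's standard form problem: counterexamples and a dimension-free reduction theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Birkhoff's problem asks whether every $n$-dimensional system $zY'=A(z)Y$ with $A=O(z^r)$ at infinity is meromorphically equivalent to one whose matrix is a polynomial of degree at most $r$. We show that the answer is negative, and we determine all pairs $(n,r)$ for which it is positive. It is negative even for $r=1$ with a diagonalizable leading coefficient. On the other hand, degree $2r$ always suffices. This follows from a bound, independent of the dimension, for the Riemann–Hilbert problem with arbitrary singularities.

## 1. Introduction

The *strong Riemann–Hilbert problem*, with which van der Put and Saito begin [PSa, §1], asks whether a differential module over $\mathbb C(z)$ can be written as a matrix equation with poles of minimal order. The answer is positive for irreducible modules with an unramified singular point [BMM], [PSa, Theorem 1.11].

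The problem has two classical special cases. One is Hilbert's 21st problem, answered negatively by Bolibruch [AB]. The other concerns a system of $n$ equations
$$zY'=A(z)Y,\qquad A(z)=z^r(A_0+A_1z^{-1}+\cdots),\qquad r\ge1, \tag{1}$$
convergent for large $|z|$. Two systems are *meromorphically equivalent* if they are related by $Y=T\tilde Y$ with $T\in GL_n(\mathbb C(\{1/z\}))$. A *standard form of degree $R$* is an equivalent system whose matrix is a polynomial in $z$ of degree at most $R$.

> **Birkhoff's problem.** Does every system (1) have a standard form of degree $r$?

### Previous results

Birkhoff [Bi] claimed this in 1913, with $T$ holomorphically invertible at infinity. Gantmacher [Ga] and Masani [Ma] disproved that stronger claim. With meromorphic $T$, the main known positive cases are:

- $A_0$ has distinct eigenvalues (Turrittin [Tu]);
- $n=2$ (Jurkat–Lutz–Peyerimhoff [JLP]) and $n=3$ (Balser [Ba1]);
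- the system is irreducible (Bolibruch [Bo1]);
- $n=4$ or $5$, and the system has two irreducible composition factors (Bolibruch [Bo2]).

The general problem has remained open; see [Ba2], [BMM], [GV]. Tang and Xu [TX, §6.2] record it as open even for $r=1$ with $A_0$ diagonalizable. The best general bound I know is due to Gontsov and Vyugin [GV]: there is always a standard form of degree $nr$.

### New results

**Theorem A.** *Every system (1) with given $n$ and $r$ has a standard form of degree $r$ if and only if*
$$n\le3,\qquad\text{or}\qquad n=4\ \text{and}\ r\le3,\qquad\text{or}\qquad n=5\ \text{and}\ r=1.$$

For example, the following system has no standard form of degree $4$:
$$zY'=\begin{pmatrix} z^4+2&1&0&z^2\\ 0&2&z^4&0\\ 0&z^3+z^{-2}&-4&z^{-4}\\ 0&0&0&z^4\end{pmatrix}Y. \tag{2}$$

**Theorem B.** *There is a system (1) with $r=1$ and $A_0$ diagonalizable that has no standard form of degree $1$.*

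The next theorem needs no hypothesis on irreducibility, ramification or resonance.

**Theorem C.** *Let $M$ be a differential module over $\mathbb C(z)$ with singular points in a finite set $\Sigma\subset\mathbb P^1$. For $x\in\Sigma$, let $r_x$ be an integer not less than the Katz invariant at $x$. Fix $a\in\Sigma$ with $r_a\ge1$, and put*
$$\kappa=\sum_{x\in\Sigma}(r_x+1)-2.$$
*Then $M$ has a basis whose connection form is holomorphic outside $\Sigma$, has Poincaré rank at most $r_x$ at each $x\ne a$, and has Poincaré rank at most $r_a+\kappa$ at $a$. The residues at the points with $r_x=0$ can be taken nonresonant.*

Here *nonresonant* means that no two eigenvalues differ by a nonzero integer.

For $M$ of dimension $n$ with an irregular point, the bound in [GV] is $r_a+(n-1)\kappa$. For Hilbert's 21st problem with $s$ singular points, Theorem C realizes any monodromy by a regular singular system that is Fuchsian at all points but one, where it has Poincaré rank at most $s$. The bound in [GV] for that case is $(n-1)(s-1)$. When $\Sigma$ is a single point, Theorem C is sharp for every $r_a\ge2$ (§7).

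**Theorem D.** *Every system (1) has a standard form of degree $2r$ with nonresonant constant term. Under this nonresonance requirement, $2r$ is optimal for every $r$. Without it, no degree $R<3r/2$ suffices in all dimensions.*

I do not determine the least universal degree between $3r/2$ and $2r$.

The positive half of Theorem A uses the results of [JLP], [Ba1], [Bo1] and [Bo2] listed above. Everything else uses only the basic theory of differential modules [PSi].

Three ideas are borrowed. Ordering exponents by means of a single Jordan block comes from Bolibruch's counterexamples [AB]. The rigidity of lattices at a ramified point is exploited in rank two in [PSa, 1.2 and 1.10]. The gap estimate (8) below follows Bolibruch and [GV, Proposition 1].

## 2. Lattices

### 2.1. Conventions

At $x\in\mathbb P^1$, let $t$ be the local parameter $z-x$ or $1/z$. Put $O=O_x=\mathbb C[[t]]$, $K=K_x=\mathbb C((t))$ and $\vartheta=\nabla_{t\,d/dt}$. A *formal module* is a differential module over $K$. The completion of $M$ at $x$ is written $M_x$.

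A lattice $L$ in a formal module has *level $r$* if $t^r\vartheta L\subset L$. Such a lattice exists exactly when the Katz invariant is at most $r$. Its *leading term* is the endomorphism of $L/tL$ induced by $t^r\vartheta$. For $r=0$ this is the residue. Lattices induced on submodules and quotients again have level $r$.

Define
$$\deg L=-\operatorname{Re}\big(\text{constant term of the trace of the matrix of }\vartheta\text{ in a basis of }L\big).$$
This does not depend on the basis and is additive in exact sequences. For $L'\subset L$ we have $\deg L'=\deg L-\dim L/L'$. The *slope* of $L$ is $\deg L/\operatorname{rank}L$.

Lattices $L_x\subset M_x$, for $x\in\Sigma$, define a vector bundle $E$ on $\mathbb P^1$ with a connection holomorphic outside $\Sigma$ [PSa, 1.8]. By the residue theorem, $\deg E=\sum_x\deg L_x$. A basis of $M$ with no poles outside $\Sigma$ and Poincaré ranks at most $r_x$ exists if and only if some lattices of levels $r_x$ make $E$ trivial. Since $H^1(\mathbb P^1,\mathcal O)=0$, an extension of trivial bundles is trivial.

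### 2.2. Standard forms as pairs of lattices

Write $\theta$ for both $z\,d/dz$ and $\nabla_{z\,d/dz}$, and write $\deg_z$ for the degree in $z$ on $K_\infty$. A system (1) is a differential module over $\mathbb C(\{1/z\})$ together with a basis $\mathbf e$ such that $\theta\mathbf e=A\mathbf e$.

By a theorem of Birkhoff [PSi, §12.1], the category of these modules is equivalent to the category of differential modules $M$ over $\mathbb C[z,z^{-1}]$ that are regular singular at $0$. In particular, an equivalence at infinity between two such modules continues to $\mathbb C^*$ and has moderate growth at $0$, so its entries are Laurent polynomials.

A standard form of degree $R$ therefore amounts to a pair $(L_0,L_\infty)$ of lattices, of levels $0$ and $R$, whose bundle is trivial. Multiplying both by the same power of $z$ gives another such pair. The two lattices have a common basis that is also a basis of $M$. This gives the following properties.

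- **(T1)** No nonzero $v\in M$ satisfies $v\in L_0$ and $zv\in L_\infty$.
- **(T2)** If $\varphi:M\to\mathbb C[z,z^{-1}]$ is a nonzero linear form with $\varphi(L_0)\subset z^kO_0$, then $\deg_z\varphi(v)\ge k$ for some $v\in L_\infty$.
- **(T3)** Subbundles have degree $\le0$, and quotient bundles have degree $\ge0$.

### 2.3. Three local lemmas

The first is the classical splitting lemma.

**Lemma 1.** *Let $r\ge1$ and let $X=\bigoplus X_i$ be a formal module. Suppose that each $X_i$ has a lattice of level $r$ whose leading term has a single eigenvalue $a_i$, with the $a_i$ distinct. Then every lattice $L\subset X$ of level $r$ equals $\bigoplus(L\cap X_i)$.*

*Proof.* Put $\delta=t^r\vartheta$. Then $(\delta-a_i)^k\to0$ $t$-adically on $X_i$. Fix $i$, and choose polynomials $\pi_k$ congruent to $1$ modulo $(x-a_i)^k$ and to $0$ modulo $(x-a_j)^k$ for $j\ne i$. For $v\in L$, the vectors $\pi_k(\delta)v\in L$ converge to the $i$-th component of $v$, and $L$ is closed. ∎

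Let $J_n(q)$ be the formal module, at $0$ or $\infty$, with basis $\varepsilon_1,\dots,\varepsilon_n$ and
$$\theta\varepsilon_i=q\varepsilon_i+\varepsilon_{i+1},\qquad \varepsilon_{n+1}=0.$$
Put $J_n=J_n(0)$ and $F_j=\sum_{i\ge j}K\varepsilon_i$. If a module at $0$ has a lattice of level $0$ whose residue is a single nilpotent Jordan block, then it is isomorphic to $J_n$, by the normal form at a nonresonant Fuchsian point.

**Lemma 2.**

*(a) Every finitely generated $\theta$-stable $O$-submodule of $J_n$ has the form $\bigoplus_{i\ge j}z^{\lambda_i}O\varepsilon_i$, with $z^{\lambda_i}O\subset z^{\lambda_{i+1}}O$. In particular, the $F_j$ are the only nonzero submodules of $J_n(q)$. At $0$, the lattices of level $0$ in $J_n$ correspond to the sequences $\lambda_1\ge\dots\ge\lambda_n$, and the $\lambda_i$ are the eigenvalues of the residue.*

*(b) At $\infty$, let $\deg_zq\le r$ and let $L\subset J_n(q)$ have level $r$. Let $z^{x_j}O\varepsilon_j$ be the lattice induced on $F_j/F_{j+1}$. Then*
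$$z^{x_j-r(n-j)}\varepsilon_i\in L\quad(i\ge j),\qquad x_{j+1}\ge x_j-r.$$

*Proof.* (a) On $z^k\sum_i\mathbb C\varepsilon_i$, the operator $\theta$ has the single eigenvalue $k$. Hence a closed $\theta$-stable subspace contains the homogeneous components of its elements. Its part of degree $k$ is stable under $\theta-k$, which is the shift $\varepsilon_i\mapsto\varepsilon_{i+1}$. That part is therefore $z^k\sum_{i\ge l}\mathbb C\varepsilon_i$ for some $l$. This proves (a).

(b) We may assume $q=0$. Take $v\in L\cap F_j$ with $\varepsilon_j$-coordinate $z^{x_j}$, and form $G=\sum_kO\theta^kv$, as in [GL]. This module is finitely generated, because $\theta$ preserves every lattice $z^a\sum O\varepsilon_i$. Its rank is at most $n-j+1$.

By Cayley–Hamilton on $G/tG$ and Nakayama's lemma, $G$ is generated by the $\theta^kv$ with $k\le n-j$. Thus $G\subset z^{r(n-j)}L$. By (a), $G$ contains $z^{x_j}\varepsilon_i$ for all $i\ge j$. This proves the first assertion. Applying it to $F_j/F_{j+2}$ gives the second. ∎

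Now let $p\ge2$ and $m=pr-1$. Consider a module $X$ at $\infty$ with basis $y_1,\dots,y_p$ and
$$\theta y_j=h_jy_j+y_{j+1}\quad(j<p),\qquad \theta y_p=h_py_p+fy_1,$$
where $h_j\in\mathbb C$ and $\deg_zf=m$. Define
$$\Big|\sum_jc_jy_j\Big|=\max_j\big(p\deg_zc_j+m(j-1)\big).$$
Each integer is the value of exactly one monomial $z^ay_j$. Moreover $|zv|=|v|+p$ and $|\theta v|=|v|+m$. So the lattice $\{|v|\le0\}$ has level $r$ and nilpotent leading term.

**Lemma 3.** *If $L\subset X$ has level $R\ge r$ and $0\neq v\in L$, then $L$ contains every $v'$ with*
$$|v'|\le|v|-p(p-1)(R-r).$$

*Proof.* The set of values of elements of $L$ is stable under subtracting $p$ and under subtracting $pR-m=p(R-r)+1$. The semigroup generated by these two coprime numbers contains every integer $\ge p(p-1)(R-r)$. Thus every value in the stated range is attained in $L$. Subtract leading terms successively and use that $L$ is closed. ∎

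## 3. The counterexamples of Theorem A

Put $n=p+2$ and $m=pr-1$. The pairs excluded in Theorem A fall into two cases.

- **Case I:** $p=2$ and $r\ge4$. Put $h=2$ and $f=z^m+z^2$.
- **Case II:** $(p-2)r\ge2$. Put $h=0$ and $f=z^m$.

Let $M$ have basis $w,y_1,\dots,y_p,u$ over $\mathbb C[z,z^{-1}]$, with
$$\begin{aligned}
\theta w&=(z^r+h)w+y_1+z^hu,\\
\theta y_1&=hy_1+y_2,\\
\theta y_j&=y_{j+1}\qquad(1<j<p),\\
\theta y_p&=fy_1+u,\\
\theta u&=z^ru.
\end{aligned}$$
Replacing $y_j$ by $z^{-r(j-1)}y_j$ gives a system of the form (1). For $p=2$ and $r=4$ it is (2). Let $S$ be the submodule spanned by the $y_j$ and $u$.

Suppose that $(L_0,L_\infty)$ is a standard form of degree $r$. We will see that the outer composition factors confine the exponents at $0$ to an interval of length $r$, while the middle factor needs more room.

**Step 1: the module at $0$.** Let $W$ be the $O_0$-span of the given basis. In Case II its residue is a single nilpotent Jordan block.

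In Case I, put
$$\eta=y_1+\tfrac12y_2+\tfrac14u,\qquad \omega=w-\tfrac14y_2-\tfrac14u.$$
Then
$$\theta\eta=2\eta+\tfrac12fy_1+\tfrac14z^ru,\qquad \theta\omega\in2\omega+\eta+z^2W.$$
So the lattice with basis $z^{-2}\omega,\ z^{-2}\eta,\ y_2,\ u$ has level $0$. Its residue acts by
$$z^{-2}\omega\mapsto z^{-2}\eta+(\text{a combination of }y_2,u),\qquad z^{-2}\eta\mapsto-\tfrac14y_2-\tfrac18u,\qquad y_2\mapsto u\mapsto0.$$
This is again a single nilpotent block.

In both cases $M_0\cong J_{p+2}$. Number its basis $\varepsilon_0,\dots,\varepsilon_{p+1}$. The residue of $W$ has eigenvalues $h,h,0,\dots,0$. Lemma 2(a) therefore gives $S_0=F_1$, $K_0u=F_{p+1}$, and
$$W=z^hO_0\varepsilon_0\oplus z^hO_0\varepsilon_1\oplus\bigoplus_{i\ge2}O_0\varepsilon_i,\qquad L_0=\bigoplus_iz^{\lambda_i}O_0\varepsilon_i, \tag{3}$$
with $\lambda_0\ge\dots\ge\lambda_{p+1}$.

**Step 2: the module at $\infty$.** Since $\deg_zf<pr$, the equations
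$$\big((z^r+\theta)^{p-1}(z^r+\theta-h)-f\big)c_1=1,\qquad \big((z^r-\theta)(z^r+h-\theta)^{p-1}-f\big)g_p=1$$
have unique solutions in $K_\infty$, and $\deg_zc_1=\deg_zg_p=-pr$.

Put $c_2=(z^r+\theta-h)c_1$ and $c_{j+1}=(z^r+\theta)c_j$ for $2\le j<p$. The vectors $y_j-c_ju$ span a submodule $X$ complementary to $K_\infty u$ in $S_\infty$. With this basis, $X$ is a module of the kind considered in Lemma 3.

Put $g_{j-1}=(z^r+h-\theta)g_j$ and $\hat w=w+\sum g_jy_j$. Then
$$\theta\hat w=(z^r+h)\hat w+(z^h+g_p)u.$$
Choose $c\in K_\infty$ with $\theta c=-z^{-h}g_p$. This is possible because the right side has negative degree. The vector $e=z^{-h}\hat w+cu$ satisfies $\theta e=z^re+u$. Hence
$$M_\infty=U\oplus X,\qquad U=K_\infty e+K_\infty u\cong J_2(z^r).$$
By Lemma 1, $L_\infty=(L_\infty\cap U)\oplus(L_\infty\cap X)$. Let $x_1,x_2$ be the integers attached to $L_\infty\cap U$ in Lemma 2(b).

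**Step 3: the exponents are close together.** By (3), $z^{\lambda_{p+1}}u\in L_0$. So (T1) gives $x_2\le\lambda_{p+1}$.

Let $\psi$ be the linear form with $\psi(w)=z^h$ and $\psi(S)=0$. Then $\psi(L_0)=z^{\lambda_0}O_0$ and $\psi(L_\infty)=z^{x_1}O_\infty$. So (T2) gives $\lambda_0\le x_1$. Together with Lemma 2(b), this yields
$$\lambda_0\le x_1\le x_2+r\le\lambda_{p+1}+r. \tag{4}$$

**Step 4: an upper bound for $L_\infty\cap X$.** Put $k=\max(\lambda_1-h,\lambda_2)$. Since $y_1\in W\cap F_1$, (3) gives $z^ky_1\in L_0$. By (T1), $z^{k+1}y_1\notin L_\infty$.

The $U$-component of $z^{k+1}y_1$ is $z^{k+1}c_1u$. It lies in $L_\infty$, because (4) gives
$$k+1-pr\le x_2+r+1-pr\le x_2.$$
So the $X$-component, which has value $p(k+1)$, does not lie in $L_\infty$. By Lemma 3 with $R=r$,
$$|v|\le pk+p-1\qquad\text{for all }v\in L_\infty\cap X. \tag{5}$$

**Step 5: a lower bound.** Put $k'=\min(\lambda_1-h,\lambda_p)$, and let $\varphi$ be the $y_p$-coordinate on $M$. We have $\varphi(W)\subset O_0$ and $\varphi(F_{p+1})=0$. So (3) gives $\varphi(L_0)\subset z^{k'}O_0$.

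Since $\varphi(e)=z^{-h}g_p$, (4) shows that on $L_\infty\cap U$
$$\deg_z\varphi\le x_1-h-pr<\lambda_{p+1}-h\le k'.$$
By (T2), some $v\in L_\infty\cap X$ has $\deg_z\varphi(v)\ge k'$. For this vector,
$$|v|\ge pk'+m(p-1). \tag{6}$$

**Step 6: the contradiction.** Comparing (5) and (6) gives
$$p(k-k')\ge(p-1)(pr-2). \tag{7}$$

In Case I, (7) says $k-k'\ge r-1$. But (4) gives $0\le\lambda_1-\lambda_2\le r$, so
$$k-k'=|\lambda_1-\lambda_2-2|\le\max(2,r-2)=r-2.$$

In Case II, (4) gives $k-k'=\lambda_1-\lambda_p\le r$. Then (7) implies $p(p-2)r\le2(p-1)$, contrary to $(p-2)r\ge2$.

This proves the "only if" part of Theorem A. ∎

## 4. Proof of Theorem C

Given a lattice $L$ in a formal module and a composition series of that module, the *weights* of $L$ are the slopes of the lattices induced on the factors. Whenever we speak of weights, a composition series is understood to have been chosen.

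The lattice induced on a nonzero submodule has slope at most the largest weight. Indeed, its graded pieces are sublattices of some of the graded pieces of $L$. Similarly, the lattice induced on a nonzero quotient has slope at least the smallest weight.

**Lemma 4.** *Let $0\to X'\to X\to X''\to0$ be an exact sequence of formal modules. Let $L'\subset X'$ and $L''\subset X''$ have level $r\ge0$. Let $\Delta$ be the largest weight of $L''$ minus the smallest weight of $L'$.*

*(i) If $\Delta<r+1$, some lattice of level $r$ in $X$ induces $L'$ and $L''$.*

*(ii) If $\Delta<r$, the off-diagonal block of its leading term can be prescribed arbitrarily.*

*Proof.* Put $H=\operatorname{Hom}_K(X'',X')$ and $H_0=\operatorname{Hom}_O(L'',L')$. In a $K$-linear splitting $X=X'\oplus X''$, the connection has an off-diagonal block $\beta\in H$. Changing the splitting adds an arbitrary element of $\vartheta H$ to $\beta$. The lattice $L'\oplus L''$ has level $r$ when $\beta\in t^{-r}H_0$. So it suffices to prove
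$$H=\vartheta H+t^{-s}H_0\qquad\text{whenever }\Delta<s+1,$$
and to take $s=r$ in (i) and $s=r-1$ in (ii).

Pair $Y\in H$ with $Z\in\operatorname{Hom}_K(X',X'')$ by the constant term of $\operatorname{tr}(ZY)$. This identifies the dual of $H/t^{-s}H_0$ with the space of $Z$ such that $Z(L')\subset t^{s+1}L''$. Such a $Z$ annihilates $\vartheta H$ exactly when it is horizontal.

Suppose that such a horizontal $Z$ is nonzero. Its image is both a quotient of $X'$ and a submodule of $X''$. The slope of $Z(L')$ is then at least the smallest weight of $L'$, and at most the largest weight of $L''$ minus $s+1$. Hence $\Delta\ge s+1$. ∎

**Lemma 5.** *Let $X$ have Katz invariant at most $r$. Then $X$ has a lattice of level $r$ with weights in $(-1,0]$. If $r\ge1$, the lattice can be chosen so that its leading term has a cyclic vector.*

*Proof.* First let $X$ be irreducible, and take $v\ne0$. The module $\sum_jO(t^r\vartheta)^jv$ spans $X$ and is contained in a lattice of level $r$. So it is itself a lattice of level $r$, and its leading term is cyclic. Multiply it by a power of $t$ to bring its slope into $(-1,0]$.

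In general, argue by induction using Lemma 4, where now $\Delta<1$. Suppose $r\ge1$. Let $v',v''$ be cyclic vectors for the leading terms $A',A''$, and put $d=\dim X''$. By Lemma 4(ii), we may take the off-diagonal block to kill $v'',\dots,(A'')^{d-2}v''$ and to send $(A'')^{d-1}v''$ to $v'$. Then $v''$ is cyclic for the whole leading term. ∎

For $r=0$, the residue of this lattice has eigenvalues with real parts in $[0,1)$. It is therefore nonresonant.

**Lemma 6.** *Let $A\in\operatorname{End}(\mathbb C^n)$ have a cyclic vector, and let $V\subset\mathbb C^n$ have codimension $s$. For all $v$ in a nonempty Zariski open set, the vectors $v,Av,\dots,A^{s-1}v$ span a complement of $V$.*

*Proof.* Let $\ell_1,\dots,\ell_s$ be equations for $V$, and let $v_0$ be cyclic. The functions $\tau\mapsto\ell_i(e^{\tau A}v_0)$ are linearly independent, so their Wronskian is not identically zero. This Wronskian is $\det(\ell_i(A^{j-1}v))_{i,j\le s}$ evaluated at $v=e^{\tau A}v_0$. ∎

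*Proof of Theorem C.* We may assume $a=\infty$. Choose lattices as in Lemma 5 at all points of $\Sigma$, with cyclic leading term at $\infty$. Write the resulting bundle as
$$E=\bigoplus_{j=1}^n\mathcal O(k_j),\qquad k_1\le\dots\le k_n.$$
We first show that
$$k_{s+1}-k_s\le\kappa\qquad\text{for all }s. \tag{8}$$

Suppose that (8) fails for some $s$, and put $E'=\bigoplus_{j>s}\mathcal O(k_j)$. The connection induces an $\mathcal O$-linear map $E'\to(E/E')\otimes\mathcal O(\kappa)$. This map vanishes for degree reasons, so $E'$ comes from a submodule. At each point of $\Sigma$, the slope of the lattice of $E'$ exceeds that of $E/E'$ by less than $1$. Therefore
$$\kappa+1\le\operatorname{slope}E'-\operatorname{slope}(E/E')<|\Sigma|.$$
But $r_a\ge1$ gives $|\Sigma|\le\kappa+1$. This proves (8).

Let $L$ be the lattice at $\infty$, and put $\delta=t^{r_a}\vartheta$. Choose a basis $e_1,\dots,e_n$ of $E|_{\mathbb A^1}$ such that the vectors $\tilde e_j=t^{-k_j}e_j$ form a basis of $L$.

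By Lemma 6, there is $v\in L$ with the following property. For every $s$, the module
$$G_s=Ov+O\delta v+\dots+O\delta^{s-1}v$$
is a complement of $\sum_{j>s}O\tilde e_j$ modulo $t$. By Nakayama's lemma it is then a complement in $L$. Let $f_s\in G_s$ be the vector with
$$f_s\in\tilde e_s+\sum_{j>s}O\tilde e_j.$$
Then $f_1,\dots,f_s$ is a basis of $G_s$. Also $\delta G_s\subset G_{s+1}$, where $G_{n+1}=L$.

Replace $L$ by
$$L^*=\bigoplus_sO\,t^{k_s}f_s.$$
Since $t^{k_s}f_s\in e_s+\sum_{j>s}Ke_j$, the new bundle has a filtration whose quotients are trivial line bundles. It is therefore trivial.

Finally, (8) gives $k_s-k_j\ge-\kappa$ for $j\le s+1$. Hence
$$\delta(t^{k_s}f_s)\in t^{k_s}G_{s+1}\subset t^{-\kappa}L^*.$$
So $L^*$ has level $r_a+\kappa$. The other lattices have not changed. ∎

Taking $\Sigma=\{0,\infty\}$, $r_0=0$ and $r_\infty=r$ gives $\kappa=r$. This proves the first assertion of Theorem D.

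## 5. The positive cases of Theorem A

The case $n=1$ is trivial. By [JLP], [Ba1], [Bo1] and [Bo2], we may assume that $M$ has at least three composition factors, and that either $n=4$, $r\le3$ or $n=5$, $r=1$. Then one of the following holds:

1. $r=1$, and all factors have rank at most $2$.
2. $r\le3$, one factor has rank $2$, and the others have rank $1$.
3. $r=1$, one factor has rank $3$, and the others have rank $1$.

### 5.1. Preparations

For a pair $(L_0,L_\infty)$, call the real parts of the eigenvalues of the residue its *exponents* $\lambda$. Denote the weights of $L_\infty$ by $\mu$, counting each as often as the rank of its factor. If the bundle has degree $0$, the $\lambda$ and the $\mu$ have the same mean.

For an irreducible module, consecutive splitting numbers of any pair of levels $(0,r)$ differ by at most $r$. Otherwise there would be a submodule, as in the proof of (8).

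Call a lattice of level $r$ at $\infty$ *tight* if its weights differ by at most $1$.

**Lemma 7.** *A formal module of Katz invariant at most $r$, where $r\ge1$, has an infinite increasing chain of tight lattices, each of colength one in the next. The chain can start at arbitrarily low degree.*

*Proof.* By the formal classification [PSi, Chapter 3], the module is a direct sum of modules $Y\otimes J_k$ with $Y$ irreducible.

Take a lattice of level $r$ in $Y$ and a complete flag stable under its leading term. These give a chain $(Y_d)_{d\in\mathbb Z}$ of lattices of level $r$, with steps of colength one. In $Y\otimes J_k$, the lattices
$$\bigoplus_{i<j}Y_d\,\varepsilon_i\ \oplus\ \bigoplus_{i\ge j}Y_{d+1}\varepsilon_i$$
form a chain of the same kind. Each step raises a smallest weight by $1/\dim Y$.

Start with all weights of all summands in one interval of length $1$. At each step, enlarge a summand that has a smallest weight. ∎

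Let $N_1,\dots,N_k$ be the successive factors of a composition series of $M$, with $N_1\subset M$. Suppose that they have standard forms of degree $r$ whose exponents and weights satisfy
$$\lambda(N_i)<\lambda(N_j)+1,\qquad \mu(N_j)<\mu(N_i)+r+1\qquad(i<j). \tag{9}$$
Apply Lemma 4(i) repeatedly at $0$ and at $\infty$. This produces lattices of levels $(0,r)$ in $M$ whose bundle is an iterated extension of trivial bundles. So $M$ has a standard form of degree $r$.

A factor of rank one has a standard form with $\lambda=\mu$ in any prescribed half-open interval of length $1$. Hence, if only one factor $N$ has rank greater than one, it suffices to prove:

> $(*)$ $N$ has a standard form of degree $r$ with all $\lambda$ and $\mu$ in one interval $[c,c+r+1)$.

Indeed, place the earlier factors in $[c,c+1)$ and the later factors in $[c+r,c+r+1)$. Then (9) holds.

### 5.2. Case 1

In each factor, take exponents in $[0,1)$ and a tight lattice giving total degree $0$. The splitting numbers differ by at most $1$, so the bundle is trivial. All weights lie in $[-\frac12,\frac32)$, and (9) holds.

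### 5.3. Case 2

Choose tight lattices $L\subset L'$ of colength one in $N_\infty$. Choose a lattice $T_0$ of level $0$ at $0$ with exponents in $[0,1)$. Let $v\in T_0$ be a primitive vector spanning a formal submodule, and put
$$T_j=O_0v+z^jT_0\qquad(0\le j\le r).$$
These lattices have level $0$, and the two exponents of each differ by less than $r+1$.

Define the *gap* of $\mathcal O(a)\oplus\mathcal O(b)$ to be $|a-b|$. We claim that one of the bundles given by $(T_j,L)$ or $(T_j,L')$ has gap zero.

Suppose not. Then all their gaps lie in $[1,r]$. Each of these bundles $E$ has a unique line subbundle $\ell$ with $2\deg\ell-\deg E\ge0$, and this number is its gap. A modification of colength one changes the number by $\pm1$. So all the subbundles $\ell$ have the same generic fibre.

The gap is therefore the sum of a constant, a contribution from $0$, and a contribution from $\infty$. The contribution from $\infty$ takes two values differing by $1$. At $0$, for some integer $d\in[0,r]$,
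$$T_j\cap\ell=z^{\max(0,j-d)}(T_0\cap\ell).$$
So the contribution from $0$ is a constant minus $|j-d|$.

Thus the largest and smallest gaps differ by at least $\lceil r/2\rceil+1$. For $r\le3$ this exceeds $r-1$, a contradiction.

Take a bundle of gap zero, and multiply its lattice at $\infty$ by a power of $z$ to make it trivial. Its exponents are at distance less than $(r+1)/2$ from the common mean. Its weights are at distance at most $\frac12$ from that mean. This proves $(*)$.

### 5.4. Case 3

Take a lattice $L_0$ for $N$ with exponents in $[0,1)$. Choose tight lattices $L\subset L'$ of colength one such that the bundle $E$ of $(L_0,L)$ has degree $0$. Then $E$ is trivial or isomorphic to $\mathcal O(1)\oplus\mathcal O\oplus\mathcal O(-1)$.

In the second case put $E_1=\mathcal O(1)$ and $E_2=\mathcal O(1)\oplus\mathcal O$. For degree reasons, $\theta E_1\subset E_2(\infty)$. The induced maps
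$$E_1\to(E_2/E_1)(\infty),\qquad E_2/E_1\to(E/E_2)(\infty)$$
are nonzero by irreducibility, so they are isomorphisms. Consequently the fibre of $E_1$ at $0$ is cyclic for the residue. Also, the fibre of $E_2$ at $\infty$ contains no eigenvector of the leading term.

Replace $L_0$ by the inverse image of a residue-invariant hyperplane in $L_0/zL_0$, chosen so that a smallest exponent increases by $1$. The hyperplane does not contain the fibre of $E_1$. So the degrees of the graded pieces become $0,0,-1$.

Next replace $L$ by $L'$. The line $L'/L$ corresponds to an eigenline of the leading term, so it lies outside the fibre of $E_2$. The degrees become $0,0,0$, and the bundle is trivial.

In either case we obtain a standard form whose three exponents differ by at most $1$, as do its three weights. All six numbers are within $\frac23$ of their common mean. This proves $(*)$ and completes the proof of Theorem A. ∎

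## 6. Proof of Theorem B

Fix distinct $a_1,\dots,a_5\in\mathbb C$, and put $m=1200$. We make no attempt to minimize the dimension.

**Step 1: a module with a section of very low degree.** We construct a module $S$ of rank $5m$, generated by a vector $y$, with two properties.

- The vectors $\theta^jy$, for $0\le j<5m$, span a lattice of level $0$ at $0$ whose residue is a single nilpotent block.
- $S_\infty\cong\bigoplus_iJ_m(a_iz)$, and all coordinates of $y$ have degree at most $-2m$.

Write $(x)_s=x(x-1)\cdots(x-s+1)$ and $\partial=d/dz$, so that $z^s\partial^s=(\theta)_s$. Define $\sigma_j$ and $\tau_j$ by
$$x^{5m}=\sum_j\sigma_j\,(x)_{5m-j},\qquad (x+2m)^m=\sum_j\tau_j\,(x)_{m-j}.$$
Then $\sigma_0=\tau_0=1$ and $\sigma_1=5m(5m-1)/2=5\tau_1$.

Put $g(x)=\prod_i(x-a_i)$. For $0\le j\le m$, choose a polynomial $c_j$ of degree at most $4j$, with coefficient $\sigma_j$ at $x^{4j}$, such that
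$$c_j(a_i)=\tau_j\,g'(a_i)^j\qquad(1\le i\le5).$$
We may take $c_0=1$ and $c_1=\tau_1g'$. For $j\ge2$ the polynomial exists by interpolation.

Put $p_j=g^{m-j}c_j$ for $j\le m$ and $p_j=\sigma_jx^{5m-j}$ for $j>m$. Let
$$P=\sum_{j=0}^{5m}z^{5m-j}p_j(\partial),$$
and let $S$ be generated by $y$ with the relation $Py=0$. The operator $P$ is monic of order $5m$ in $\theta$, has polynomial coefficients, and satisfies $P\equiv\theta^{5m}\pmod z$. This gives the first property.

The substitution $\partial\mapsto\partial+a_i$ turns $P$ into
$$g'(a_i)^mz^{4m}\Big((\theta+2m)^m+\sum_{l\ge1}z^{-l}Q_{i,l}(\theta)\Big),$$
for certain polynomials $Q_{i,l}$. Let $\nu$ be the shift $\varepsilon_j\mapsto\varepsilon_{j+1}$ on $\mathbb C^m$. Then $\nu^m=0$, and $(\nu-l)^m$ is invertible for $l\ge1$. So $Pv=0$ can be solved recursively in $J_m(a_iz)$, with
$$v=z^{-2m}\big(\varepsilon_1+O(1/z)\big).$$

By Lemma 2(a), $v$ generates $J_m(a_iz)$. Thus $y\mapsto v$ defines a surjection $S_\infty\to J_m(a_iz)$. The five targets have no common composition factors, so $S_\infty$ surjects onto their direct sum. The dimensions agree, which gives the second property.

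**Step 2: the module $M$.** Put $b_i=4^{i-1}$, so that $\sum b_i=341$. Let $B_i$ be the module over $\mathbb C[z,z^{-1}]$ defined by the same formulas as $J_{b_i}(a_iz)$. Starting from $M^6=S$, we form extensions
$$0\to M^{i+1}\to M^i\to B_i\to0\qquad(i=5,\dots,1).$$
We require that $M^i$ be a single Jordan block at $0$, and that its $a_iz$-component at $\infty$ be a single Jordan block.

Such extensions exist. An extension is given by a matrix $\beta$ of Laurent polynomials. Over $K_0$ or $K_\infty$, in Jordan bases, a change of splitting removes the components of $\beta$ between different exponential parts. It also removes the nonconstant terms of the remaining components. The two Jordan blocks then merge precisely when one constant coefficient is nonzero: the one from the last basis vector of the quotient to the first basis vector of the submodule.

Laurent polynomials are dense in both completions. So each of the two requirements is the nonvanishing of a nonzero linear functional of $\beta$, and a general $\beta$ satisfies both.

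Let $M=M^1$. It has rank $n=5m+341=6341$, and
$$M_0\cong J_n,\qquad M_\infty\cong\bigoplus_iJ_{b_i+m}(a_iz).$$
We choose the bases at $\infty$ so that the last $m$ vectors of each block are those of $S_\infty$. They span a lattice of level $1$ with diagonalizable leading term. A convergent basis of this lattice gives a system (1) with $r=1$ and $A_0$ diagonalizable.

**Step 3: there is no standard form.** Suppose that $(L_0,L_\infty)$ is a standard form of degree $1$. Multiply by a power of $z$ so that $\lambda_{341}\ge0\ge\lambda_{342}$ in Lemma 2(a). Then $y\in L_0$.

At $0$, the lattice induced on $S$ has degree $\ge0$, and those induced on the quotients $M/M^{j+1}$ have degree $\le0$. By (T3), the opposite inequalities hold at $\infty$.

By Lemma 1, $L_\infty$ is the direct sum of its five components. In the $i$-th component, let $\xi_i$ be the integer $x_{b_i+1}$ of Lemma 2(b). It belongs to the first basis vector lying in $S_\infty$. Put
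$$\eta_i=\xi_i+\frac{b_i+1}{2},\qquad T_j=\sum_{i\le j}b_i\eta_i,\qquad T_0=0.$$

We use the inequalities $x_{l+1}\ge x_l-1$. They show that the degree at $\infty$ of $M/M^{j+1}$ is at most $T_j$. They also show that the degree at $\infty$ of $S$ is at least $\sum_i\big(m\xi_i-m(m-1)/2\big)$. Hence
$$T_j\ge0\quad(1\le j\le5),\qquad \sum_i\eta_i\le\frac n2.$$
Summation by parts gives
$$\sum_i\eta_i=\sum_{j=1}^4\frac{3T_j}{b_{j+1}}+\frac{T_5}{b_5}.$$
It follows that $\eta_i\ge-T_{i-1}/b_i\ge-n/6$. Therefore
$$\xi_i\ge-\frac{6341}{6}-\frac{257}{2}>-m.$$

By Lemma 2(b), $L_\infty$ contains $z^{\xi_i-m+1}\varepsilon$ for every basis vector $\varepsilon$ of the $i$-th component of $S_\infty$. So it contains every vector of $S_\infty$ whose coordinates have degree at most $-2m+1$. In particular $zy\in L_\infty$, contradicting (T1). ∎

## 7. Lower bounds

In this section $m=pr-1$ and $R\ge r$, and we use the values $|v|$ of Lemma 3.

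**Sharpness of Theorem C for one singular point.** Let $r\ge2$, and consider
$$y'''=z^{3r-4}y.$$
Here $\Sigma=\{\infty\}$ and $\kappa=r-1$. The basis $y_j=z^{j-1}y^{(j-1)}$ puts this module in the setting of Lemma 3 with $p=3$.

At $0$, the only lattice without a pole is the span of $y,y',y''$. Suppose that a lattice $L_\infty$ of level $R$ makes the bundle trivial. By (T2), applied to the $y''$-coordinate, $L_\infty$ contains a vector of value at least $|y''|=2m-6$. By (T1) it does not contain $zy$, which has value $3$. Lemma 3 gives
$$2m-6-6(R-r)<3.$$
Hence $R\ge2r-1=r+\kappa$.

**Nonresonant standard forms.** Consider $\theta^3y=z^{3r-1}y$, whose Katz invariant at infinity is $r-\frac13$. By Lemma 2(a), a nonresonant lattice at $0$ is, up to a power of $z$, the span of $y,\theta y,\theta^2y$. The same argument gives $2m-6(R-r)<3$. Hence $R\ge2r$.

**Arbitrary standard forms.** Let $N$ have basis $y_1,\dots,y_p$, with $\theta y_j=y_{j+1}$ for $j<p$ and $\theta y_p=z^my_1$. Let $M$ be the extension of $N$ by $N$ whose off-diagonal block is
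$$\beta(y_p)=y_1+y_p,\qquad \beta(y_j)=0\quad(j<p).$$
Its Katz invariant is $r-1/p$, so it comes from a system (1). Its residue is a single nilpotent block, so $M_0\cong J_{2p}$.

Suppose that $M$ has a standard form of degree $R$. By Lemma 2(a), we may normalize it so that, at $0$, the lattice of the submodule contains $\sum O_0y_j$ and the lattice of the quotient is contained in $\sum O_0y_j$.

Let $L'$ and $L''$ be the lattices induced at $\infty$ on the submodule and the quotient. Regard both as lattices in $N_\infty$, and put $c=p(p-1)(R-r)$. By (T1), (T2) and Lemma 3,
$$L'\subset\{|v|<p+c\},\qquad L''\supset\{|v|\le m(p-1)-c\}.$$

In a splitting adapted to $L_\infty$, the off-diagonal block maps $L''$ into $z^RL'$. Its trace has constant term $1$, because $\operatorname{tr}\beta=1$ and a change of splitting alters the trace by an element of $\theta K_\infty$. So this block cannot map $L''$ into $z^{-1}L''$. Therefore $z^{R+1}L'\not\subset L''$, which gives
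$$2p(p-1)(R-r)+p(R+2)>(pr-1)(p-1).$$
If $R<3r/2$, this inequality fails for large $p$. This completes the proof of Theorem D. ∎
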